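\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}\newcommand{\bb}{\mathfrak b}
\newcommand{\ft}{\mathfrak t}\newcommand{\la}{\lambda}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}\newcommand{\sO}{\mathsf O}
\newcommand{\lr}[1]{\langle #1\rangle}
\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Ext}{Ext}
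\DeclareMathOperator{\Fl}{Fl}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Mat}{Mat}

\begin{document}
\title{DAHA and twisted wild Hitchin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The iteration of DAHA automorphisms along Newton pairs, due to Cherednik
and Danilenko, is shown to govern the perverse filtration of Hitchin
systems with ramified irregular singularities. For generic residues we
find the perverse-graded weight polynomials in any genus, with any number
of poles and arbitrary iterated torus knots at the poles. For the
projective line with one pole we find the perverse Poincar\'e polynomials
for all torus knots and all multiplicities. This proves the Dolbeault
form of the refined conjecture of Chuang, Diaconescu, Donagi, Nawata and
Pantev, stated for the knots $T(\ell,k\ell-1)$.
\end{abstract}
\maketitle
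\tableofcontents

\setcounter{section}{-1}
\section{\sc Introduction}

The {\em DAHA iteration\,} of \cite{CD} is applied in this paper to the
cohomology of moduli spaces of irregular Higgs bundles. In \cite{CD}, one
applies the automorphism attached to a Newton pair, projects onto the
polynomial representation, and repeats this for the next pair. The result
is evaluated at a point, which gives a knot invariant. We omit the
evaluation. The resulting linear map turns out to be the contribution of
a ramified pole to the {\em perverse filtration\,} of a Hitchin system.

Formulas for such filtrations in terms of Macdonald polynomials were
conjectured, on the side of character varieties, in \cite{HLRV} for tame
poles and in \cite{HMW} for unramified irregular ones. The ramified, or
{\em twisted\,}, case \cite{BY} was considered by Chuang, Diaconescu,
Donagi, Nawata and Pantev \cite{CDDNP}. For $\PP^1$ with one pole of type
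$T(\ell,k\ell-1)$ and any multiplicity, they conjectured a formula for
the perverse Poincar\'e polynomial in terms of the colored refined
invariants of this knot. They compared it with Betti numbers in several
cases with $\ell=2$. Their derivation needs a torus action, and they give
no refined formula in higher genus or for iterated knots.

We prove their formula for every torus knot (Theorem \ref{TORUS}). It is
deduced from a count valid in any genus and for any Newton pairs, which
also gives Theorem \ref{MAIN}. The counts of Higgs bundles in
\cite{Sch,Me,FSS} allow no ramified poles and do not see the perverse
filtration.
\smallskip

The filtration is read from the zeta functions of the spectral curves by
the theorem of \cite{MY,MS}. We sum these zeta functions as orbital
integrals with an additional vector, in the spirit of \cite{JZ,Yun}.
Poisson summation reduces this to a sum over nilpotent endomorphisms.
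Both the global and the local calculation rely on the fact that the
dilation of a test function acts as the automorphism $\tau_-$. The
anti-involution $\varphi$ of DAHA comes from exchanging the two
coordinates of a plane curve.

Several methods are adapted from other settings: Brion's vertex formula
\cite{Br}, DeBacker's descent \cite{DB}, the local trace formula
\cite{Wa}, Yu's half-depth lattices \cite{Yu}, and Mellit's use of
$\PP^1$ to recognize Macdonald polynomials \cite{Me}. The link between
the DAHA iteration and ordinary Shalika germs is due to Kivinen and Tsai
\cite{KT}, who also anticipated its deformation by zeta functions. Our
auxiliary Theorem \ref{ITER} is a point-count form of a conjecture in
\cite{CD}. Local counts of this kind are the subject of \cite{Ob,MP}; we
prove what we need and claim no priority for it.

All our results are on the Dolbeault side. Section \ref{sec:END} lists
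what is not proved.

\section{\sc DAHA and Macdonald polynomials}
\subsection{\bf Symmetric functions}
Let $\Lambda=\oplus\Lambda_n$ be the ring of symmetric functions over
$\Q(A,B)$, with the Hall product $\lr{\,,}$ and the evaluation
$\ev f=f(1,0,0,\ldots)$. Put
\[
M_\rho=\prod_j(1-A^{\rho_j})(1-B^{\rho_j}),\quad M=M_{(1)},\quad
\epsilon_\rho=(-1)^{|\rho|-\ell(\rho)}.
\]
Define $f\mapsto f^*$ linearly by $p_\rho^*=\epsilon_\rho M_\rho p_\rho$,
and let $\lr{f,g}_*=\lr{f,g^*}$. Let $H_\la$ be the modified Macdonald
polynomials with parameters $A,B$, so $\ev H_\la=1$. In terms of the arms
$a$ and legs $l$ of the boxes of $\la$, set
\[
\nabla_\la=\prod A^aB^l,\quad
w_\la=\prod(A^a-B^{l+1})(A^{a+1}-B^l),\quad
b_\la=\!\sum_{(i,j)\in\la}\!A^{j-1}B^{i-1}.
\]
Let $\nabla H_\la=\nabla_\la H_\la$ and
$\{f,g\}=\ev\nabla^{-1}(\nabla f\cdot\nabla g)$. We use three known
identities, in which the bar inverts $A$ and $B$:
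\begin{align}
&\Exp[-WW'/M]=\sum\nolimits_\la H_\la[W]H_\la[W']/w_\la,\label{cauchy}\\
&[z^0]\,H_\la[W+M/z]\Exp[-zW]=(1-Mb_\la)H_\la[W],\label{macop}\\
&\{f,H_\la\}=f[1-\overline M\,\overline b_\la].\label{mehta}
\end{align}
See \cite{GHT} for the first two. The third is the stable form of the
difference Macdonald--Mehta identity \cite{Ch}. The functionals in
(\ref{mehta}) are distinct characters of $\Lambda$, so the form $\{\,,\}$
is nondegenerate.

\subsection{\bf The iteration}
The multiplication operators and their transposes for $\{\,,\}$ generate
the positive part of the stable spherical DAHA \cite{SV,GN}.
Transposition is the anti-involution $\varphi$, and conjugation by
$\nabla^{-1}$ is $\tau_-$. For $f\in\Lambda$ and coprime $r>0$ and $s$,
the Euclidean algorithm defines operators on $\Lambda$ by
\begin{equation}\label{euclid}
\begin{gathered}
\sO_{1,0}(f)=f\cdot,\qquad
\sO_{r,s+r}(f)=\nabla^{-1}\sO_{r,s}(f)\nabla,\\
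\sO_{r,s}(f)=\varphi(\sO_{s,r}(f))\quad\hbox{for }0<s<r.
\end{gathered}
\end{equation}
Let $\cG_{r,s}(f)=\sO_{r,s}(f)(1)$ be the projection onto the polynomial
representation. The iteration of \cite{CD} is
\[
\cG=\cG_{r_1,s_1}\circ\cdots\circ\cG_{r_\ell,s_\ell}:\
\Lambda_m\to\Lambda_{r_1\cdots r_\ell m}.
\]
Up to normalization, $\cG(H_\mu)[1-a]$ is the $\mu$-colored
superpolynomial of the iterated torus knot. The map $\cG$ is symmetric in
$A$ and $B$, because $\nabla$ is. It does not change if consecutive pairs
$(1,s),(r',s')$ are replaced by $(r',s'+sr')$.

\section{\sc Twisted Hitchin systems}
\subsection{\bf Spectral curves}
Let $X$ be a smooth projective complex curve of genus $g$. An
{\em irregular type\,} at a point with local coordinate $x=\varpi^r$ is
an element $\beta\in\varpi^{-1}\C[\varpi^{-1}]$ whose conjugates
$\zeta\beta=\beta(\zeta\varpi)$, $\zeta^r=1$, are distinct. For
$\zeta\ne1$, let $d_\zeta$ be the pole order of $\zeta\beta-\beta$ in
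$\varpi$. The {\em Newton pairs\,} are the coprime pairs defined by
\begin{equation}\label{puiseux}
\beta+\alpha=x^{\frac{s_1}{r_1}}\bigl(c_1+x^{\frac{s_2}{r_1r_2}}
(c_2+\cdots+x^{\frac{s_\ell}{r_1\cdots r_\ell}}\alpha)\bigr),
\qquad c_j\ne0,
\end{equation}
where $\alpha$ is an indeterminate constant. Thus $r_1\cdots r_\ell=r$,
$r_\ell=1$, and $s_j>0$ for $j>1$.

Fix a nonempty finite set of points $p_i$ with types $\beta_i$. The
{\em spectral surface\,} $S$ is $T^*(X\setminus\{p_i\})$ with one affine
line $D_i$ added over each $p_i$. Near $D_i=\{\varpi=0\}$ it has
coordinates $(\varpi,\gamma)$, in which the tautological form is
$\beta_i\,dx/x+\gamma\,d\varpi/\varpi$. It is open in an iterated blow-up
of a ruled surface, and $K_S=-D$ for $D=\sum D_i$; see \cite{KS,CDDNP}.

A compact curve in $S$ of degree $n$ over $X$ meets $D_i$ in $m_i$ points
$\gamma_{ij}$, where $n/m_i$ is the ramification index of $\beta_i$. The
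sum of all these {\em residues\,} is zero. We call $\gamma=(\gamma_{ij})$
{\em generic\,} if the residues at each point are distinct and no
subcollection of sizes $m_in'/n$, with $0<n'<n$, has zero sum.

For generic $\gamma$, the curves $C$ with these residues are integral.
They form the complement $\cA_\gamma$ of a hyperplane in a linear system
(or the empty set). Counting the zeros of the discriminant gives their
arithmetic genus:
\begin{equation}\label{genus}
g_C=1+n^2(g-1)+\tfrac12\sum_i\Bigl(n^2-m_i+m_i^2\sum_{\zeta\ne1}
d_{i,\zeta}\Bigr).
\end{equation}
Let $h:\cM_\gamma\to\cA_\gamma$ be the relative compactified Jacobian of
any fixed degree. Its points push forward to Higgs bundles of rank $n$
with the prescribed polar parts. It is smooth of dimension $2g_C$ by
Mukai's theorem, applied to the symplectic surface obtained by blowing up
the points $\gamma_{ij}$ and removing the strict transform of $D$.

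For a proper map $h$ from a smooth variety of dimension $2d$, we write
$\Gr^P_i$ for the contribution of ${}^p\mathcal H^{i-d}(Rh_*\Q[2d])$ to
the cohomology.

\subsection{\bf Main theorems}
Given a type with iteration $\cG$, define
$\Phi:\Lambda_{rm}\to\Lambda_m$ by
\[
\lr{\Phi f,f'}_*=(AB)^{m-rm}\lr{f,\cG f'}_*,
\]
and let $\Phi=0$ in the degrees not divisible by $r$. Put
\begin{gather}
\Omega_\la=\frac1{w_\la}\prod_{\square\in\la}B^{g(2l+1)}
\prod_{j=1}^{2g}(1-\alpha_jA^aB^{-l-1}),\notag\\
\cZ=\sum_\la\Omega_\la\prod_i(\Phi_iH_\la)[W_i],\qquad
\mathbb H=-M\Log\cZ.\label{series}
\end{gather}
The plethystic logarithm acts on $A,B,\alpha_j$ and the alphabets $W_i$.

\begin{theorem}\label{MAIN}
For any $X$, any irregular types and generic $\gamma$,
\[
\sum_{i,j,w}(-1)^jt^iz^w\dim\Gr^W_w\Gr^P_iH^j_c(\cM_\gamma)
=A^{g_C}\Bigl\langle\mathbb H,\prod_ih_1[W_i]^{m_i}\Bigr\rangle,
\]
where $A=tz^2$, $B=t^{-1}$ and $\alpha_j=z$.
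\end{theorem}

{\sf Torus knots.}
Now let $X=\PP^1$ with affine coordinate $x$. Take one pole at infinity,
with the type of the form $y\,dx$ on the curve $y^r=x^s$, for coprime
$r,s>0$. Let $\cM_m$ be the moduli space of stable pure sheaves on $S$
with compact support, of degree $rm$ over $X$ and of fixed Euler
characteristic prime to $m$, whose restriction to $D$ is killed by
$\gamma$. Its dimension is $2g_m$, where
$g_m=1+m^2(rs-r-s-1)/2$. For $(r,s)=(\ell,(\mathsf n-2)\ell-1)$, the
spectral correspondence of \cite{CDDNP} identifies it with their space
$\mathcal H_{\mathsf n,\ell,m}$. Set
\[
\cW_\mu=(-AB)^{(1-r)|\mu|}\,\nabla_\mu^{-rs-1}\,
\ev\nabla\cG_{r,-s}(H_\mu).
\]
This is the extreme $a$-coefficient of the reduced $\mu$-colored
superpolynomial of the torus knot in zero framing. It equals $1$ for
$r=1$.

\begin{theorem}\label{TORUS}
(i) The cohomology of $\cM_m$ is pure.

(ii) Let $P_m=\sum_{i,j}t^i(-z)^j\dim\Gr^P_iH^j(\cM_m)$. For
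$A=t^{-1}z^{-2}$ and $B=t$,
\begin{equation}\label{cddnp}
\Exp\Bigl[-\frac1M\sum_{m\ge1}A^{g_m}P_m\,T^m\Bigr]
=\sum_\mu\frac{\nabla_\mu^{(r-1)(s-1)}\,\cW_\mu}{w_\mu}\,T^{|\mu|}.
\end{equation}
\end{theorem}

{\sf Comments.}
The two sides of (\ref{cddnp}) are the Gopakumar--Vafa expansion and the
torus knot expansion in Sections 1.3 and 1.4 of \cite{CDDNP}, whose
equality is the conjecture there. In their variables, $A=q/y$ and
$B=1/(qy)$, and $T$ is a monomial multiple of their counting variable.
Their principal specialization and the value on the unknot combine into
$1/w_\mu$. We take the DAHA definition of the refined knot invariants;
see \cite{GN} for the comparison with refined Chern--Simons theory.

\subsection{\bf Numerical confirmations}
These are not used in the proofs.

$(\mathbf 1)$: $T(2,2d+1)$, $m=1$. One has $\cG_{2,1}(h_1)=h_2$ and
$\nabla h_2=-ABe_2$. So $\cW_\square=A^d+A^{d-1}B+\cdots+B^d$ and
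$P_1=1+(tz)^2+\cdots+(tz)^{2d}$.

$(\mathbf 2)$: $T(2,5)$, $m=2$. The known two-box superpolynomial
\cite{FGS} gives
\[
B^4+(A+A^2)B^3+(A^2+A^3+A^4)B^2+(A^5+A^6)B+A^8
\]
as the numerator for $\mu=(2)$. Exchanging $A$ and $B$ gives the one for
$(1,1)$. At $t=1$, formula (\ref{cddnp}) then yields
\[
P_2=1+z^2+3z^4+4z^6+4z^8+2z^{10}.
\]
This is the polynomial $P_{5,2,2}$ found by localization in \cite{CDDNP}.

\section{\sc Test functions}
Until Section \ref{sec:GEOM}, we work over $k=\mathbb F_q$. We fix a
transcendental $t$ with $q^{-1}<t<1$ and put
\[
A=qt,\qquad B=t^{-1}.
\]
The number $t'=1/(qt)$ is in the same range, and $t\mapsto t'$ exchanges
$A$ and $B$. For fixed discrete data, only finitely many ranks occur
below, and the characteristic is taken large with respect to them. We
also enlarge $k$ so that $X$ has enough rational points and a theta
characteristic $\kappa$, and so that $k$ contains the finitely many roots
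of constants that we need.

\subsection{\bf Coinvariants}
Let $F=k((x))$, $O=k[[x]]$, $V=F^n$, $\g=\End V$, $G=GL(V)$, and let
$K=GL_n(O)$ have volume $1$. Write $[L:L']$ for the relative
$k$-dimension of two lattices, and put $\chi(g)=t^{[gO^n:O^n]}$.

A {\em test function\,} is a locally constant compactly supported
function $f(\theta,v)$ on $\g\times V$. A $K$-invariant function $h$ on
$\g$ is identified with $h\otimes1_{O^n}$, and $h(\theta|L)$ denotes its
value in a basis of the lattice $L$. The {\em standard\,} function is
$1_{\g(O)}$. A functional is {\em equivariant\,} if it kills the
{\em coboundaries\,} $gf-\chi(g)^{-1}f$.

Let $\cC_n$ be the space of test functions modulo coboundaries and
functions that vanish for all nilpotent $\theta$. The dilation
$(\mathsf Df)(\theta,v)=f(\theta/x,v)$ acts invertibly on $\cC_n$.

For $\theta\in\g(k)$, let $\Fl(\theta)\in\Lambda_n$ be the generating
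function of the $\theta$-stable flags by the dimensions of their steps.
It is multiplicative for operators with coprime characteristic
polynomials, and equals the $n$th power sum if the characteristic
polynomial is irreducible. The nilpotent classes give the modified
Hall--Littlewood basis of $\Lambda_n$. Let
$f_\mu(\theta)=\lr{\Fl(\theta\bmod x),h_\mu}$ on $\g(O)$, and zero
elsewhere.

The next lemma is the normal form of \cite{AH}. We need it for graded
modules too.

\begin{lemma}\label{JORDAN}
Let $U$ be a finite-dimensional vector space or a finitely generated
$\mathbb R$-graded $k[x^{\pm1}]$-module. Let $\theta$ be a nilpotent
endomorphism and $v$ a vector, both homogeneous in the second case. There
is a Jordan basis with a grading $U=\oplus_{j\in\Z}U(j)$ such that
$\theta$ has degree $1$, $v\in U(0)$, and the map
\[
\End(U)(\ge0)\to\End(U)(\ge1)\oplus U(\ge0),\qquad
Y\mapsto([Y,\theta],Yv)
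\]
is onto.
\end{lemma}

\begin{proof}
Choose a (homogeneous) Jordan basis in which each nonzero component of
$v$ is a basis vector. If this vector has $b$ predecessors and $a$
successors, assign to its block the interval $[-b,a]$. A map of blocks
sends it to the vector with data $(b',a')$ whenever $b'\ge b$ and
$a'\le a$. So we can remove components until the intervals are strictly
nested.

Join these intervals into a chain that starts with the empty interval
$[0,-1]$ and grows by one at a time. At each stage extend first to the
left and then to the right; after the last interval extend only to the
left. Grade every block by the interval of its length in this chain. Then
the centralizer of $\theta$ takes $v$ onto $U(\ge0)$. It has no elements
of negative degree, since the intervals are nested. By duality for the
trace form, $[\,\cdot\,,\theta]$ maps degree $j$ onto degree $j+1$ for all
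$j\ge0$.
\end{proof}

\subsection{\bf Descent}
An additive norm $\nu$ on $V$ defines the lattices
$V_{\nu,a}=\{\nu\ge a\}$ and
$\g_{\nu,a}=\{\theta:\theta V_{\nu,b}\subset V_{\nu,a+b}\ \forall b\}$.
The index $a+$ means a strict inequality. Fix $\sigma\in\Q$ and put
$\mathcal U_{\nu,a}=\g_{\nu,\sigma+a}\times V_{\nu,a}$. The following is
the descent of \cite{DB} with a vector added.

\begin{lemma}\label{DESCENT}
Let $f$ be invariant under translation of $\theta$ by some
$\g_{\nu,\sigma+}$. Work modulo coboundaries and functions supported
where $\theta$ has an eigenvalue of valuation $<\sigma$. Then $f$ is a
sum of functions on $\mathcal U_{\nu',0}/\mathcal U_{\nu',0+}$ for
various norms $\nu'$.
\end{lemma}

\begin{proof}
After adding a constant to $\nu$, we may assume that $f$ is the indicator
of $\xi+\mathcal U_{\nu,0+}$, where $\xi\in\mathcal U_{\nu,-d}$ and
$d>0$. Let $(\bar\theta,\bar v)$ be the image of $\xi$ in
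$\mathcal U_{\nu,-d}/\mathcal U_{\nu,-d+}$. If $\bar\theta$ is not
nilpotent, every $\theta$ in the support has an eigenvalue of valuation
$\sigma-d$, and we are done.

Otherwise apply Lemma \ref{JORDAN} to the graded module of $\nu$, and
lift the basis to $V$. Averaging over the group $1+\g_{\nu,d}$ replaces
$f$ by a multiple of the indicator of $\xi+\mathcal L$. Here
$\mathcal L/\mathcal U_{\nu,0+}$ is the image of
$Y\mapsto([Y,\bar\theta],Y\bar v)$ in
$\mathcal U_{\nu,0}/\mathcal U_{\nu,0+}$. Let $\nu'$ be obtained by adding
$\varepsilon(j+1)$ to the values of $\nu$ on the basis vectors of degree
$j$. For small $\varepsilon>0$, the lemma gives
\[
\mathcal U_{\nu',0+}\subset\mathcal L,\qquad
\xi+\mathcal L\subset\mathcal U_{\nu',-d+\varepsilon}.
\]
So $d$ has decreased.

To make the process stop, minimize $d''\ge0$ over the norms $\nu''$ split
by the same basis and subject to
$\mathcal U_{\nu'',0+}\subset\mathcal U_{\nu',0+}$ and
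$\mathcal U_{\nu',-d+\varepsilon}\subset\mathcal U_{\nu'',-d''}$. These
are non-strict linear inequalities with coefficients $0,\pm1$ and
constant terms in $\Z+\Z\sigma$. The minimum is attained, and its
denominator is bounded in terms of $n$ and $\sigma$. Split the function
into cosets of $\mathcal U_{\nu'',0+}$ and repeat. We reach $d=0$ in
finitely many steps.
\end{proof}

\begin{proposition}\label{SPAN}
Let $L$ be a lattice.

(i) If $f$ is invariant under translation by $\End L$, it is a
combination of the $f_\mu$ modulo coboundaries and functions that vanish
on all $\theta$ with integral eigenvalues.

(ii) If $f$ is invariant under translation by $x\End L$, the same holds
with eigenvalues of positive valuation in place of integral ones.

(iii) $\dim\cC_n\le\dim\Lambda_n$.
\end{proposition}

\begin{proof}
Consider the $GL_n(k)$-invariant functions on the pairs
$(\theta,v)\in\g(k)\times k^n$ with $\theta$ nilpotent. They are spanned
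by the averages of the indicators of the spaces $\g(\ge1)\times U(\ge0)$
from Lemma \ref{JORDAN}. Indeed, the orbit of the given pair is dense in
such a space and stabilizers are connected, so these averages are
triangular with respect to the dimension of orbits.

(i) Use Lemma \ref{DESCENT} with $-1/n<\sigma<0$. The values of $\nu'$
modulo $\Z$ have a gap longer than $|\sigma|$. The lattice at this gap is
stable under $\g_{\nu',\sigma}$; move a suitable multiple of it to $O^n$.
We obtain a function on $\g(k)\times k^n$ invariant under translation by
a parabolic subalgebra. Average it over $K$. Its finite Fourier transform
in $\theta$ is supported on nilpotent pairs.

Transforming back, we get a combination of averages of
$1_{\g(\ge0)}\otimes1_{U(\ge0)}$. The preimage of $U(\ge0)$ is a member of
the lattice chain that defines the preimage of $\g(\ge0)$. Move this
member to $O^n$ and average over $K$. The result is a multiple of some
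$f_\mu$.

(ii) Take $\sigma=0$ and discard the non-nilpotent classes modulo $x$.
The same argument, without the Fourier transform, leads to invariant
functions of $\theta\bmod x$. On nilpotent classes these are spanned by
the $f_\mu$.

(iii) Finitely many test functions satisfy (i) after a common dilation.
\end{proof}

\section{\sc Nilpotent sums}
Let $\hat\zeta_X(y)=y^{1-g}\zeta_X(y)$, so that
$\hat\zeta_X(1/qy)=\hat\zeta_X(y)$. From now on the $\alpha_j$ are the
Frobenius eigenvalues of $X$. Then
\begin{equation}\label{omega}
\Omega_\la=\nabla_\la^{g-1}\prod_{\square\in\la}
\hat\zeta_X(q^at^{a+l+1}).
\end{equation}

\subsection{\bf Abel summation}
We count two kinds of objects.

(N) A bundle $E$ of rank $n$ with a nilpotent endomorphism and a section.
The weight is $t^{\chi(E)}$, where $\chi(E)$ is the Euler characteristic.

(Q) Take the tree with vertices $j\in\Z$ and $\infty$ and with edges
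$\{j,j+1\}$ and $\{0,\infty\}$, oriented in any way. An object consists
of bundles $E_j$ of ranks $n_j$ and degrees $d_j$, with
$E_\infty=\mathcal O$, and a map $E_a\to E_b\otimes\kappa$ for each
arrow. The weight is
$\prod_jy_j^{d_j}\prod_{a\to b}q^{-(n_ad_b-n_bd_a)/2}$.

In both cases, let $f=\otimes f_p$ be a product of local test functions,
almost all standard. Given the bundles, sum $f$ over the rational maps
and sections. Multiply by the weight and by $u^{\rm ht}$, where
${\rm ht}$ is the sum of $h^0+h^1$ over the bundles. Then integrate over
the adelic quotient of the product of general linear groups. For
$K$-invariant $f$, this is the sum over bundles with the factor
$1/|\Aut|$. We get a power series in $u$.

\begin{lemma}\label{ABEL}
This series is rational. Its denominator is a product of factors
$1-q^{e/2}y^{\pm\alpha}u^{|\alpha|}$ with $e\in\Z$ and nonzero dimension
vectors $\alpha$, where $y=t$ in case {\rm(N)}. Its value at $u=1$ is
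equivariant in every $f_p$.
\end{lemma}

\begin{proof}
Fix a level structure adapted to $f$, and a rational point $o$ outside it
where $f$ is standard. List the Harder--Narasimhan slopes of all the
bundles together with $0$. Call a gap in this list {\em wide\,} if it
exceeds a large constant $C$. The bundles split along such a gap. To
{\em widen\,} it, twist the part on the far side from $0$, of dimension
vector $\alpha$, by $\mathcal O(\pm o)$.

The blocks of maps and automorphisms that go down across the gap vanish.
Those that go up are equidistributed modulo the level, by Riemann--Roch,
and do not affect nilpotency. So widening is a bijection onto the classes
where this gap exceeds $C+1$. It multiplies a term by
$q^{e/2}y^{\pm\alpha}u^{|\alpha|}$, with $e$ depending only on the ranks
and the sign. Every class is obtained uniquely by widening from one of
the finitely many classes with all gaps at most $C+1$. The series is thus
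a finite sum of products of geometric series.

Translating $f_p$ by a group element multiplies the weight by a constant.
It also changes ${\rm ht}$ by a bounded function, which is invariant
under widening if $C$ is large. This multiplies each of the finitely many
products by a power of $u$.
\end{proof}

We denote the value at $u=1$ by $J(f)$ in case (N), and by
$R_{\mathbf n}(f;y)$ in case (Q). For standard $f$, each edge contributes
$q^{(h^0+h^1)/2}$ for the bundle $\mathcal Hom(E_a,E_b\otimes\kappa)$. By
Serre duality, the value $R_{\mathbf n}(y)$ for standard $f$ does not
depend on the orientation.

\subsection{\bf The quiver}
The {\em content vector\,} of a partition counts its boxes on each
diagonal. For a box, let $y_{\rm hook}$ be the product of the $y_j$ over
the contents of its hook.

\begin{proposition}\label{QUIVER}
(i) Suppose that no $y^\alpha$ is a power of $q^{1/2}$. The space of
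local equivariant functionals in case {\rm(Q)} has dimension at most $1$.
It is zero unless $\mathbf n$ is a content vector.

(ii) For the content vector of $\la$,
\[
R_\la(y)=q^{(g-1)\sum_j\binom{n_j}2}\prod_{\square\in\la}
\hat\zeta_X(q^{-1/2}y_{\rm hook}).
\]
\end{proposition}

\begin{proof}
(i) Put $\varepsilon_j=n_{j+1}-n_j+[j\ge0]$, where the bracket is $1$ if
the condition holds and $0$ otherwise. The Tits form equals
$1+\sum\varepsilon_j(\varepsilon_j-1)/2$. It is at least $1$, with
equality exactly for content vectors. An indecomposable representation
with $n_\infty=1$ is absolutely indecomposable. By Kac's theorem
\cite{Kac}, it can exist only if the form is at most $1$, and it is
unique if the form is $1$. The other indecomposables are interval
modules. So there are finitely many orbits.

Suppose that a representation has a summand of dimension $\alpha$
vanishing at $\infty$. Its stabilizer contains multiplication by $x$ on
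this summand, where our character differs from the modulus character.
Such an orbit carries no equivariant functional. Filtering by orbits
gives (i).

(ii) The group and the representation space have equal dimensions, so the
dense orbit has trivial stabilizer. Its complement is therefore the zero
set of a semi-invariant $\Delta$. The count $R^\circ(f;y)$ of the objects
with generic fiber in the dense orbit is an Euler product. The lattices
in a local factor are at distance $O({\rm val}\,\Delta)$ from the
standard ones. So $R^\circ$ converges absolutely for $y$ near a high
power of the character $|\Delta|$. In this region $R=R^\circ$ if one $f_p$
is supported on the dense orbit. By (i), $R=R^\circ$ for the standard
function too.

Remove from $\la$ a corner of content $j$, and let $m=n_j$. The sum $N$
of the bundles at the neighbors of $j$ has rank $2m-1$; let $d$ be its
degree. Orient the tree so that $j$ is a source for $\la$ and a sink for
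$\la-\square$. The reflection functor matches the dense orbits. With the
other bundles fixed, $E_j$ runs over the subsheaves of finite colength in
a subbundle $N'\subset N\otimes\kappa$ of rank $m$ and degree $d'$. The
reflected bundle runs over the bundles of rank $m-1$ containing
$(N\otimes\kappa/N')\otimes\kappa^{-2}$, which has degree $d-d'+g-1$.

Give the reflected vertex the variable $y_j^{-1}$, and put
$\eta=y_jq^{m-1/2}$. The two sums are
\[
\eta^{d'}q^{-md/2}\prod_{i=0}^{m-1}\zeta_X(q^i/\eta),\qquad
\eta^{d'-d+1-g}q^{(m-1)d/2}\prod_{i=0}^{m-2}\zeta_X(q^i/\eta).
\]
Their ratio is $y_j^d\,q^{(m-1)(g-1)}\hat\zeta_X(q^{-1/2}y_j)$. Hence
\[
R_\la(y)=q^{(n_j-1)(g-1)}\hat\zeta_X(q^{-1/2}y_j)\,
R_{\la-\square}(s_jy),
\]
where $s_j$ inverts $y_j$ and multiplies $y_{j\pm1}$ by $y_j$. This
substitution takes the hook monomials of $\la-\square$ to those of the
same boxes in $\la$. Induction completes the proof.
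\end{proof}

\subsection{\bf The Macdonald expansion}
\begin{theorem}\label{GLOBAL}
(i) There is an isomorphism $\cC_n\to\Lambda_n$, $f\mapsto[f]$, such that
$[f_\mu]=h_\mu$.

(ii) For any test functions $f_i$ at rational points $p_i$, and standard
ones elsewhere,
\[
J(\otimes f_i)=\sum_{|\la|=n}\Omega_\la\prod_i\lr{H_\la,[f_i]}.
\]

(iii) $\lr{H_\la,[\mathsf Df]}=q^{-\binom n2}\nabla_\la\lr{H_\la,[f]}$.
\end{theorem}

\begin{proof}
Take the functions $\Fl[W_i]$ at the $p_i$, and $\mathsf D^N$ of the
standard function at another rational point $o$. Let $J_N$ be the
resulting sum. For $N>0$ it runs over all $\phi:E\to E(-No)$, since these
are automatically nilpotent.
\smallskip

{\sf Vertices.}
There are finitely many indecomposable bundles of rank at most $n$ up to
twisting by $\mathcal O(o)$. Fix a list $I_1,\ldots,I_m$ of
representatives, of total rank $n$. Write $E=\oplus I_i(e_io)$, with the
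$e_i$ weakly decreasing among equal $I_i$. Let $\Psi_N(e)$ be the term of
$E$ in $J_N$, extended by zero to $e\in\Z^m$.

Consider the walls $e_i=0$, $e_i=e_{i'}$ and $e_i-e_{i'}=N$. For a
nonempty set $Q$ of indices, let $T_Q$ add $1$ to the $e_i$ with
$i\in Q$. There is a constant $C$, independent of $N$, with the following
property. If $e$ is farther than $C$ from all the walls moved by $T_Q$,
then
\[
\Psi_N(T_Qe)=q^at^{{\rm rk}\,Q}\,\Psi_N(e),\qquad |a|\le C,
\]
where $a$ depends only on the sides of these walls on which $e$ lies.
Indeed, each space of maps or sections affected by $T_Q$ is either zero,
or has the Riemann--Roch dimension and surjects onto the fibers at the
$p_i$.

Put $\Delta=\prod_{Q,a}(T_Q-q^at^{{\rm rk}\,Q})$. Given $e$, join
$i,i'\in\{0,\ldots,m\}$ if $e$ is near a wall involving $e_i-e_{i'}$,
where $e_0=0$. If this graph has a component $Q$ not containing $0$, one
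factor of $\Delta$ kills $\Psi_N$ near $e$. So $\Delta\Psi_N$ is supported
within a bounded distance of the points $N\mathbf j$, where
$\mathbf j\in\Z^m$ and $|j_i|\le m$. The same argument with $u$ included
shows that the Abel sum of $\Psi_N$ is $\sum_e\Delta\Psi_N(e)/\Delta(1)$.

Near $N\mathbf j$, for large $N$, write
$E=\oplus_jE_j\otimes\kappa^{j+1}(jNo)$. The blocks of $\phi$ that raise
$j$ by one, and the component of the section in degree $0$, form an
object of type (Q). The higher blocks are equidistributed at the $p_i$,
and we average $\Fl$ over them. The remaining blocks vanish. By
Riemann--Roch, $\Psi_N$ equals the term of case (Q) for
\[
y_j=t\,q^{(\varepsilon_{j-1}+\varepsilon_j)/2},
\]
multiplied by
\begin{equation}\label{monom}
q^{-N\sum_{j<j'}n_jn_{j'}}
\bigl(t^{\sum jn_j}q^{\sum_{j>0}jn_j}\bigr)^{N+g-1}.
\end{equation}
The Abel sums in case (Q) are computed by the same operator $\Delta$. So
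$J_N$ is the sum over $\mathbf n$ of $R_{\mathbf n}$, for the averaged
functions, times (\ref{monom}).
\smallskip

{\sf Eva\-lua\-tion.}
By Proposition \ref{QUIVER}, only content vectors contribute. Each $p_i$
multiplies $R_\la(y)$ by a symmetric function $H'_\la[W_i]$, which does
not depend on $X$ and satisfies $\ev H'_\la=1$.

If a hook has the contents $b,\ldots,b'$, then $\varepsilon_{b-1}=1$,
$\varepsilon_{b'}=0$, and $\varepsilon_b+\cdots+\varepsilon_{b'-1}$ is its
arm. So $q^{-1/2}y_{\rm hook}=q^at^{a+l+1}$. Also,
$\sum jn_j=\sum(a-l)$ and $\sum_{j>0}jn_j+\sum\binom{n_j}2=\sum a$. With
(\ref{omega}), this gives
\begin{equation}\label{twist}
J_N=\sum_{|\la|=n}\bigl(q^{-\binom n2}\nabla_\la\bigr)^N\,
\Omega_\la\prod_iH'_\la[W_i]
\end{equation}
for large $N$. By Lemma \ref{ABEL}, $J$ factors through $\cC_n$ at $o$.
This space is finite-dimensional and $\mathsf D$ is invertible on it. So
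both sides of (\ref{twist}) satisfy a linear recurrence with nonzero
constant term, and (\ref{twist}) holds for all $N\in\Z$.
\smallskip

{\sf The projective line.}
Take $X=\PP^1$ and $N=0$, and sum over $n$. Bundles with flags at $0$ and
$\infty$ are sums of parabolic line bundles. There are $q^{m^2-m}$
nilpotent matrices of size $m$, and
$\sum_mq^{m^2-m}T^m/|GL_m(k)|=\Exp[T/(q-1)]$. The Abel sum of
$q^{\max(d,0)}t^d/(q-1)$ over $d\in\Z$ is $-1/M$. So the two-point sum is
$J^{(2)}=\Exp[-WW'/M]$.

This kernel is nondegenerate. Hence the $H'_\la$ form a basis, and the
$f_\mu$ are independent in $\cC_n$. Proposition \ref{SPAN} now gives (i).

Next add a line in the fiber at $1$, that is, the function $f_{(n-1,1)}$.
Label parabolic line bundles by the degree and the two flag indices. The
maps from $(d,i,j)$ to $(d',i',j')$ are the sections of
$\mathcal O(d'-d-[i<i']-[j<j'])$. Automorphisms move the line into a sum
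of line bundles with no nonzero maps between them. This summand is unique
up to isomorphism and has only scalar endomorphisms.

The absence of maps means that the $i$'s are distinct, the $j$'s are
distinct, and $d'-d=[j<j']$ whenever $i<i'$. Given the two sets of indices
and the total degree, there is exactly one solution, and its degrees
differ by at most $1$. So the three-point sum is
\[
J^{(3)}=-M^{-1}J^{(2)}\sum\nolimits_{m\ge1}e_m[W]e_m[W'].
\]
By (\ref{macop}), this is the operator $H_\la\mapsto b_\la H_\la$ applied
to $J^{(2)}$. Comparing with (\ref{twist}), we see that each $H'_\la$ is
an eigenvector of this operator. Its spectrum is simple, so
$H'_\la=H_{\pi\la}$ for a permutation $\pi$.

By (\ref{cauchy}), $w_\la=w_{\pi\la}$. The zeros of $w_\la$ as a function
of $t$ determine the multiset of pairs $(a,l)$. So $\pi$ preserves
$\nabla_\la$, and it preserves $\Omega_\la$ for every $X$. We may
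therefore replace $H'_\la$ by $H_\la$ in (\ref{twist}), which gives (ii).

Finally, multiplying $\phi$ by a rational function on $\PP^1$ moves the
dilation from $o$ to $0$. So (iii) follows from (\ref{twist}) with two
points and $N=1$.
\end{proof}

\section{\sc Newton pairs}
\subsection{\bf Orbital series}
Let $c\in F[y]$ be monic and separable of degree $n$. Let $\tilde R$ be
the maximal order of $V=F[y]/(c)$, identified with $O^n$, and let
$\delta(c)=[\tilde R:\oplus_{i<n}Oy^i]$. The integral
\[
Z_c(f)=\int_Gf\bigl(g^{-1}(y,1)\bigr)\chi(g)\,dg
\]
is an equivariant functional. It converges because the orbit of $y$ is
closed and the integral over its centralizer is a Tate integral. For
$c\in O[y]$ and $R=O[y]/(c)$, put
\[
\cF_c=q^{-\delta(c)}\sum_Lt^{[L:\tilde R]}\,\Fl(y|L/xL)\in\Lambda_n,
\]
where $L$ runs over the $R$-stable lattices containing $R$.

This series does not change when the roots are translated by a constant.
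It is multiplicative for polynomials that are coprime modulo $x$. Its
evaluation $\ev\cF_c$ depends only on the ring $R$. Proposition
\ref{SPAN} gives
\begin{equation}\label{germ}
Z_c(f)=q^{\delta(c)}\lr{\cF_c,[f]}
\end{equation}
for $f$ as in part (i) there. The same holds for $f$ as in part (ii) if
the roots of $c$ have positive valuation.

Let $x*c$ be obtained by multiplying the roots by $x$. Then
$\delta(x*c)=\delta(c)+\binom n2$. Applying (\ref{germ}) to
$\mathsf D^{-1}f_\mu$ and using Theorem \ref{GLOBAL}(iii), we get
\begin{equation}\label{tau}
\cF_{x*c}=\nabla^{-1}\cF_c.
\end{equation}
We use (\ref{tau}) to define $\cF_c$ for non-integral $c$.

\begin{lemma}\label{OPER}
Let all roots of $c$ have valuation $\sigma\ge0$, and fix $m$. There is a
linear map $\sO_c:\Lambda_m\to\Lambda_{n+m}$ such that
$\cF_{cc'}=\sO_c\cF_{c'}$ for every $c'$ of degree $m$ whose roots have
valuation at least $\sigma+2$. If $m\sigma<1$, it suffices that these
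valuations be positive.
\end{lemma}

\begin{proof}
Apply Lemma \ref{DESCENT} to $f_\mu$ in rank $n+m$, with this $\sigma$.
Let $V=V_1\oplus V_2$ and $\theta=\theta_1\oplus\theta_2$ correspond to
$cc'$. Suppose that $\theta\in\g_{\nu,\sigma}$, and write $\sigma=a/b$.
The projection onto $V_1$ is a limit of powers of $\theta^b/x^a$. So $\nu$
is a direct sum of norms $\nu_1$ and $\nu_2$.

In a given $G$-orbit, such norms form finitely many orbits of
$GL(V_1)\times GL(V_2)$. Hence $Z_{cc'}(f_\mu)$ is a finite sum of
products $Z_c(f')Z_{c'}(f'')$. The functions $f',f''$ do not depend on
$c'$, and each $f''$ is invariant under some $\g_{\nu_2,\sigma+}$.

The latter contains $x^{\lceil\sigma\rceil+1}\End L$ for some lattice $L$.
If $m\sigma<1$, the values of $\nu_2$ have a gap longer than $\sigma$, and
it contains $x\End L$ for the lattice at this gap. By (\ref{germ}) and
(\ref{tau}), $q^{-\delta(c')}Z_{c'}(f'')$ is linear in $\cF_{c'}$. It
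remains to note that $\delta(cc')=\delta(c)+\delta(c')+nm\sigma$.
\end{proof}

\subsection{\bf Exchanging the coordinates}
\begin{theorem}\label{ITER}
Let the roots of $c$ be the conjugates of the right-hand side of
(\ref{puiseux}), up to terms of higher order. Here $s_1$ is arbitrary,
$r_\ell=1$, $c_j\in k^\times$, and $\alpha$ runs over the roots of a
separable polynomial over $k$ with irreducible factors of degrees
$\rho_j$. Then
\[
\prod\nolimits_j(1-t^{\rho_j})\,\cF_c=\cG(p_\rho).
\]
\end{theorem}

\begin{proof}
If $\ell=1$ and $s_1=0$, the order $R$ is unramified and the formula is
immediate. By (\ref{tau}), it holds whenever $\ell=1$. In particular, for
each $N$ the polynomials with roots $x^N\alpha$, $\alpha\ne0$, give
spanning sets of the spaces $\Lambda_m$. Call them {\em probes}.

Let $\ell>1$. Put $\cF'=\cG'(p_\rho)/\prod(1-t^{\rho_j})$, where $\cG'$
omits the first pair. By (\ref{tau}) we may assume that $s_1\ge0$. We
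prove that
\[
\sO_c=\sO_{r_1,s_1}(\cF'),
\]
by induction on $\deg c$ and then on $\ell$. The theorem follows by
applying both sides to $1$.

Formula (\ref{tau}) gives $\sO_{x*c}=\nabla^{-1}\sO_c\nabla$, so we may
assume that $0\le s_1<r_1$. If $s_1=0$, then $r_1=1$ and $\sO_c$ is
multiplication by $\cF_c$. Translating the roots by $c_1$ removes the
first pair, so $\cF_c=\cF'$.

Let $0<s_1<r_1$. Write $c^\vee$ for the Weierstrass polynomial of the same
germ with $x$ and $y$ exchanged. By the inversion formula for Puiseux
series, its first pair is $(s_1,r_1)$. The remaining pairs give the same
$\cG'$, and $\alpha$ changes by an affine substitution over $k$. Since
$\deg c^\vee<\deg c$, we have $\sO_{c^\vee}=\sO_{s_1,r_1}(\cF')$.

Take probes $e,e'$ with $N$ large. The roots of $e^\vee$ have valuation
$1/N$, so the last assertion of Lemma \ref{OPER} applies to it. Put
$L_e=\ev\circ\,\sO_{e^\vee}$. The polynomials $e^\vee ce'$ and
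$e'^\vee c^\vee e$ define isomorphic rings. Therefore
\begin{equation}\label{swap}
L_e(\sO_c\cF_{e'})=L_{e'}(\sO_{c^\vee}\cF_e).
\end{equation}

This identity also holds with $e'=1$ and with $c$ replaced by a polynomial
with roots $x\alpha$, $\alpha\neq0$. For such $c$ we know that
$\sO_c=\sO_{c^\vee}=\nabla^{-1}f\nabla$, where the $f$ span $\Lambda$ in
each degree. We obtain $L_e(\nabla^{-1}f)=\ev\nabla^{-1}(f\,\nabla\cF_e)$,
that is, $L_e=\{\cF_e,\,\cdot\,\}$. So (\ref{swap}) for the original $c$
says that $\sO_c=\varphi(\sO_{c^\vee})$, in agreement with
(\ref{euclid}).
\end{proof}

\subsection{\bf The Fourier transform}
Fix a nontrivial additive character $\psi$ of $k$. Let $(\Theta,\phi)$ be
the constant term of $\tr\Theta\phi$. Define $\hat h$ using the kernel
$\psi((\Theta,\phi))$ and the self-dual measure on $\g$.

Let $\gamma\in\mathfrak{gl}_m(k)$ be regular semisimple of type $\rho$.
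The Springer--Kazhdan formula (see \cite{Le}) states that
\begin{equation}\label{springer}
\sum_{\gamma'\sim\gamma}\psi(\tr\gamma'\phi)
=\epsilon_\rho\,q^{\binom m2}\,\mathsf R_\gamma(\phi).
\end{equation}
Here $\mathsf R_\gamma$ is the Deligne--Lusztig induction of
$\psi(\tr\gamma\,\cdot)$ from $k[\gamma]$. For nilpotent $\phi$, it is the
Green function $\lr{\Fl(\phi),p_\rho}$.

Given a type $\beta$, put $O'=k[[\varpi]]$ and $n=rm$, and identify $O^n$
with $O'^m$. Let $\Theta_0=\beta+\gamma/r$ and
$\ft_+=\varpi O'\otimes k[\gamma]$. The elements of $\Theta_0+\ft_+$ are
regular semisimple and pairwise non-conjugate. Their discriminants have
the absolute value $\mathsf d=q^{m^2\sum d_\zeta}$. For a compact open
group $K'\supset(O'\otimes k[\gamma])^\times$, the Weyl integration
formula gives
\begin{equation}\label{weyl}
\vol\bigl({\rm Ad}\,K'(\Theta_0+\ft_+)\bigr)
=\vol(K')\,\mathsf d\big/\prod\nolimits_j(q^{\rho_j}-1),
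\end{equation}
where both volumes are taken in $\g$. Let $h_{\beta,\gamma}$ be the
indicator of ${\rm Ad}\,K(\Theta_0+\ft_+)$.

\begin{proposition}\label{FOURIER}
One has
$[\hat h_{\beta,\gamma}]=q^{m/2-n}\,\mathsf d^{1/2}\,
\cG(p_\rho)^*/M_\rho$.
\end{proposition}

\begin{proof}
Write $h=h_{\beta,\gamma}$ and $L_0=O^n$, with $\vol L_0=1$. Consider
\[
\mathsf B_t(f,h)=\sum_Lt^{[L:L_0]}\vol(L\cap L_0)
\int_\g f(\theta|L)\,h(\theta|L_0)\,d\theta.
\]
Writing the volume as an integral over $v$, we get
\[
\mathsf B_t(f,h)=\int h(\theta)\,\tau_t(\theta)\,
Z_{c(\theta)}(f)\,d\theta,\qquad
\tau_t(\theta)=\int_{L_0}t^{[\tilde R_\theta v:L_0]}dv,
\]
where $c(\theta)$ is the characteristic polynomial. This converges
absolutely for $q^{-1}<t<1$ whenever $h$ is supported on regular
semisimple elements. Exchanging the two lattices and applying Plancherel's
formula to each term gives
\begin{equation}\label{local}
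\mathsf B_{t'}(f,h)=\mathsf B_t\bigl(\hat h,\hat f(-\,\cdot)\bigr).
\end{equation}

Fix a regular semisimple class modulo $x$, of any type $\mu\vdash n$. Let
$\hat f(-\,\cdot)$ be $\mathsf D^N$ of its indicator, with $N$ large. Then
both sides of (\ref{local}) converge absolutely. By (\ref{germ}) and
(\ref{tau}), the right side is a nonzero multiple of
$\lr{\nabla^{-N}p_\mu,[\hat h]}$, with a factor independent of $h$.

On the left side, $Z_c(f)$ is $q^{\delta(c)}$ times a linear function of
$\cF_c$, taken at $t'$. By Theorem \ref{ITER} and the symmetry of $\cG$,
this series is $\cG(p_\rho)/\prod(1-t'^{\rho_j})$ on the support of $h$.
There $L_0$ is a module over the maximal order, so
$\tau_{t'}=\prod(1-q^{-\rho_j})/(1-t^{\rho_j})$. The discriminant of the
maximal order has valuation $n-m$, so
$q^{\delta}\mathsf d=q^{(m-n)/2}\mathsf d^{1/2}$. Using (\ref{weyl}), we
conclude that
\[
[\hat h]=\mathsf C\bigl(q^{(m-n)/2}\mathsf d^{1/2}\,
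\cG(p_\rho)/M_\rho\bigr).
\]
The linear operator $\mathsf C$ on $\Lambda_n$ can be taken the same for
any finite set of functions $h$. Include the functions with $\beta=0$ and
$r=1$. For these, (\ref{springer}) gives
$[\hat h]=q^{-n/2}p_\rho^*/M_\rho$. Hence $\mathsf Cf=q^{-n/2}f^*$.
\end{proof}

\section{\sc Counting spectral curves}
Let $\gamma$ be a generic collection of residues over $k$, such that
Frobenius acts on the residues at $p_i$ with cycle type $\rho^i$. Put
$p_\rho=\prod p_{\rho^i}[W_i]$ and $\epsilon_\rho=\prod\epsilon_{\rho^i}$.
Let $\hat\zeta_C(t)=\sum_d|{\rm Hilb}^d(C)(k)|\,t^{d+1-g_C}$.

\begin{theorem}\label{COUNT}
One has
$\sum_{C\in\cA_\gamma(k)}\hat\zeta_C(t)
=\epsilon_\rho\,q^{g_C}\lr{\Log\cZ,p_\rho}$.
\end{theorem}

\subsection{\bf Level structures}
We first interpret $\hat h_{\beta,\gamma}$ in an additive category. Write
$\End_F k((\varpi))=\oplus_\zeta k((\varpi))\zeta$. For $\zeta\ne1$,
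choose positive integers $k_\zeta$ with
\[
k_\zeta+k_{\zeta^{-1}}=d_\zeta+1,\qquad|k_\zeta-k_{\zeta^{-1}}|\le1.
\]
This is possible for $\zeta=-1$, since $d_{-1}$ is odd. Put
$\bb=O'\oplus\bigoplus_{\zeta\ne1}\varpi^{k_\zeta}O'\zeta$.

As $d_{\zeta\zeta'}\le\max(d_\zeta,d_{\zeta'})$, this is a ring. It is
local, with residue field $k$; let $\bb_+$ be its radical. The functional
$(\beta,\cdot)$ vanishes on commutators in $\bb$, because
$k_\zeta+k_{\zeta^{-1}}>d_\zeta$. The dual lattices are
\[
\bb^\perp=\varpi O'\oplus\bigoplus\nolimits_{\zeta\ne1}
\varpi^{k_\zeta-d_\zeta}O'\zeta,\qquad\bb_+^\perp=k\oplus\bb^\perp.
\]
It follows that
$U=\bigcup_{\gamma'\sim\gamma}(\beta+\gamma'/r+\Mat_m(\bb^\perp))$ is
stable under $GL_m(\bb)$.

The set $U$ contains ${\rm Ad}\,GL_m(\bb)(\Theta_0+\ft_+)$. These two
compact open sets have the same volume, by (\ref{weyl}) and the equality
$\vol(\Mat_m\bb)^2=q^{m^2}/\mathsf d$. So they coincide. Hence the support
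of $h_{\beta,\gamma}$ is the disjoint union of the sets $gUg^{-1}$ for
$g\in K/GL_m(\bb)$. By (\ref{springer}), the Fourier transform of $1_U$ is
supported on $\Mat_m(\bb)$, where it equals
\begin{equation}\label{hatu}
\epsilon_\rho\,q^{-m/2}\mathsf d^{1/2}\,\psi((\beta,\phi))\,
\mathsf R_\gamma(\bar\phi),\qquad\bar\phi=\phi\bmod\bb_+.
\end{equation}

Consider the bundles with a $GL_{m_i}(\bb_i)$-level structure at each
$p_i$. Morphisms are the maps whose local matrices have entries in
$\bb_i$. This category is additive. Since the $\bb_i$ are local,
idempotents split, and an object with an action of $\mathbb F_{q^e}$ is
the same as an object over $\mathbb F_{q^e}$.

Count the objects $E$ with a nilpotent endomorphism $\phi$, with the
weight
\[
\frac{q^{h^0(E)}t^{\chi(E)}u^{{\rm ht}(E)}}{|\Aut E|}
\prod_i\psi((\beta_i,\phi))\,\Fl(\bar\phi_i)[W_i].
\]
Call the resulting series $Z$. By (\ref{hatu}), its pairing with $p_\rho$
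at $u=1$ is $J(\otimes f_i)$, where
$f_i=\epsilon_{\rho^i}q^{m_i/2}\mathsf d_i^{-1/2}
\hat h_{\beta_i,\gamma_i}$. Proposition \ref{FOURIER} gives
$\lr{H_\la,[f_i]}=\lr{\Phi_iH_\la,p_{\rho^i}}$. By Theorem \ref{GLOBAL},
\begin{equation}\label{zz}
Z|_{u=1}=\cZ.
\end{equation}
Let $Z^{(e)}$ be the same series over $\mathbb F_{q^e}$, with $t^e$ and
$u^e$.

\subsection{\bf Proof of Theorem \ref{COUNT}}
Consider the torsion-free sheaves of rank one on the curves
$C\in\cA_\gamma(k)$. By the spectral correspondence, they are the pairs
$(E,\theta)$ with $\theta$ regular away from the $p_i$ and
$h_{\beta_i,\gamma_i}(\Theta_i)=1$, where $\theta=\Theta_i\,dx/x$ at
$p_i$.

Sum $q^{h^0}t^\chi u^{\rm ht}/(q-1)$ over these sheaves. Without the
factor $q^{h^0}$, the Abel sum would be zero, since twisting by
$\mathcal O(o)$ gives two-sided geometric series. As $C$ is Gorenstein,
sheaves with a nonzero section are dual to ideals. So our sum at $u=1$ is
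$\sum_C\hat\zeta_C(t)$.

Apply Poisson summation to $\theta$, for each $E$. By (\ref{hatu}) and
(\ref{genus}), we obtain
\[
q^{n^2(g-1)}\prod_i\bigl(\epsilon_{\rho^i}q^{(n^2-m_i)/2}
\mathsf d_i^{1/2}\bigr)\cdot\Sigma=\epsilon_\rho\,q^{g_C-1}\,\Sigma.
\]
Here $\Sigma$ is defined like $Z$, but with all endomorphisms $\phi$ and
with $\mathsf R_{\gamma_i}$ in place of $\Fl$. The rest of the argument
follows \cite{HLRV}.

Index the parts of all the $\rho^i$ by a set $I$. Let
$\gamma_j\in\mathbb F_{q^{\rho_j}}$, $j\in I$, represent the Frobenius
orbits of the residues. Decompose $(E,\phi)$ into primary components,
indexed by the monic irreducible polynomials $\pi$ over $k$. The character
formula for $\mathsf R_\gamma$ gives
\[
\Sigma=\Bigl\langle\prod_\pi Z^{(\deg\pi)}[W_\pi],\
\prod_{j\in I}\ \sum_{\alpha\in\mathbb F_{q^{\rho_j}}}
\psi({\rm Tr}\,\alpha\gamma_j)\,
p_{\rho_j/\deg\alpha}[W_{i(j),\pi(\alpha)}]\Bigr\rangle.
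\]
Here each $\pi$ has its own alphabets, $\pi(\alpha)$ is the minimal
polynomial, and $i(j)$ is the point to which $j$ belongs.

Power sums act by derivations in this pairing. So $\Sigma$ is a sum, over
the set partitions of $I$, of products of the analogous pairings with
$\sum_\pi\log Z^{(\deg\pi)}$. Translating $\pi$ by $a\in k$ multiplies the
term of a block $I'$ by $\psi(a\sum_{j\in I'}{\rm Tr}\,\gamma_j)$. By
genericity, only the block $I$ survives.

For this block, fix a degree $e$ dividing all the $\rho_j$. Sum the
product of the characters over $\pi$ of degree $e$ and over the choices of
roots $\alpha_j$. Write the roots as Frobenius conjugates of the first
one; there are $e^{|I|-1}$ choices of the exponents. Apply M\"obius
inversion over the subfields $\mathbb F_{q^d}$ containing the first root.
The sum over $\mathbb F_{q^d}$ vanishes unless a subcollection of residues
of sizes $m_i/d$ has zero sum, that is, unless $d=1$. The total is
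$q\,\mu(e)\,e^{|I|-1}$. Therefore
\[
\Sigma=q\sum_e\frac{\mu(e)}e\,e^{|I|}\lr{\log Z^{(e)},p_{\rho/e}}.
\]
By (\ref{zz}), this equals $q\lr{\Log\cZ,p_\rho}$ at $u=1$. \qed

\section{\sc The perverse filtration}\label{sec:GEOM}
\subsection{\bf Proof of Theorem \ref{MAIN}}
We use the following theorem \cite{MY,MS}. Consider a flat projective
family of integral locally planar complex curves over a smooth base, with
smooth relative compactified Jacobian. Then the relative Hilbert schemes
are smooth. For them and for the Jacobian, all perverse summands of the
direct image of the constant sheaf have full support.

Apply this to $\cA_\gamma$, spread out, and reduce to a finite field $k$
of large characteristic. Full support extends Macdonald's formula for
symmetric powers from the smooth curves to all the curves, compatibly with
Frobenius. Summing over $\cA_\gamma(k)$ and using Theorem \ref{COUNT}, we
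get
\begin{align}
\sum_{i,j}(-1)^jt^i&\tr\bigl({\rm Fr},\Gr^P_iH^j_c(\cM_\gamma)\bigr)
\label{trace}\\
&=(1-t)(1-qt)\,t^{g_C-1}\sum_C\hat\zeta_C(t)
=\epsilon_\rho A^{g_C}\lr{\mathbb H,p_\rho}.\notag
\end{align}

Choose $k$ so that the residues are rational. Then (\ref{trace}) holds
over all finite extensions of $k$. After clearing denominators, it is an
equality of virtual multisets of Frobenius eigenvalues. Replace each
eigenvalue of weight $w$ by $z^w$. For a general reduction, Frobenius
weights agree with Hodge weights and the perverse filtration is preserved.
This gives the theorem. \qed

\subsection{\bf Proof of Theorem \ref{TORUS}}
We pass from generic residues to the zero residue by Springer theory, as
is done for tame poles in \cite{HMMS}.

Let $\cM$ be defined like $\cM_m$, without the condition on the
restriction to $D$. It is projective over the affine space $\cA$ of
compact curves of degree $rm$ in $S$. The equations of these curves have
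the leading quasi-homogeneous part $(y^r-x^s)^m$. So the action
$(x,y)\mapsto(\tau^rx,\tau^sy)$ contracts $\cA$ to a point. It multiplies
the residues by $\tau^{r+s}$.

For a stable sheaf $\mathcal E$, Serre duality gives
$\Ext^2(\mathcal E,\mathcal E)=\Hom(\mathcal E,\mathcal E(-D))^*=0$. It
also gives the exact sequence
\[
\Ext^1(\mathcal E,\mathcal E)\to\Ext^1_D(\mathcal E|_D,\mathcal E|_D)
\to\Hom(\mathcal E,\mathcal E)^*=\C.
\]
The operator $\gamma$ on $\mathcal E|_D$ has zero trace. So $\cM$ is
smooth, and so is the residue map $\cM\to[\mathfrak{sl}_m/PGL_m]$. Its
fiber over $0$ is $\cM_m$.

Let $\widetilde\cM\to\cM$ be the pullback of the Grothendieck--Springer
map. It is smooth over the Cartan subalgebra $\ft$ and proper over
$\widetilde\cA=\cA\times_{\ft/S_m}\ft$. Its fiber over a generic $\gamma$
is $\cM_\gamma$, with $g_C=g_m+b$ for $b=\binom m2$.

The variety $\widetilde\cM$ is semiprojective: the limits as $\tau\to0$
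exist, and the fixed locus is projective. Such a smooth variety has pure
cohomology, equal to that of its core. For a smooth equivariant map from
it onto a line of positive weight, restriction to any fiber is an
isomorphism in cohomology \cite[\S1.3]{HRV}. Applying this over the lines
in $\ft$, we see that $H^*(\widetilde\cM)\to H^*(\widetilde\cM_\gamma)$ is
an isomorphism for all $\gamma\in\ft$.

The direct image of $\Q$ on $\widetilde\cA$ is $S_m$-equivariant and
locally acyclic over $\ft$. By the decomposition theorem, its perverse
cohomology sheaves are direct summands, so they are locally acyclic too.
They therefore restrict to shifted perverse sheaves on each fiber. Hence
the isomorphisms above identify the perverse filtrations.

Reduce the whole family to $k$ and take generic residues of type $\rho$.
The Frobenius of $\cM_\gamma$ then corresponds to Frobenius composed with
a permutation of cycle type $\rho$. By (\ref{trace}), Poincar\'e duality
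and purity, the graded trace of this permutation on
$\Gr^PH^*(\widetilde\cM_0)$ is
\[
\epsilon_\rho\,A^{-g_m-b}\lr{\mathbb H,p_\rho},\qquad
A=t^{-1}z^{-2},\ B=t.
\]
So the sign component has the polynomial $A^{-g_m-b}\lr{\mathbb H,h_m}$.

The sign component of the Springer sheaf is the skyscraper at $0$, in
degree $2b$ and of weight $2b$. Thus the sign component above is
$H^*(\cM_m)$, with degrees and weights raised by $2b$ and perverse indices
raised by $b$. This proves (i), and shows that
$A^{g_m}P_m=\lr{\mathbb H,h_m}$. In other words, the left side of
(\ref{cddnp}) is $\cZ$ for the one-letter alphabet $W=T$.

It remains to compute $\cZ$. Formula (\ref{cauchy}) means that
$\lr{H_\la,H_\mu}_*=(-1)^{|\la|}w_\la\delta_{\la\mu}$. So
$\sum_\la\lr{H_\la,f}_*/w_\la=(-1)^n\ev f$ for $f\in\Lambda_n$, and
(\ref{series}) becomes
\[
\cZ=\sum_\mu(-AB)^{(1-r)|\mu|}\,\ev\cG(H_\mu)\,H_\mu[W]/w_\mu.
\]
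Here $\beta=-\varpi^{-r-s}$, with the Newton pairs $(r,-r-s)$ and
$(1,r+s)$. Hence $\cG(H_\mu)=\nabla_\mu^{-r-s}\,\nabla\cG_{r,-s}(H_\mu)$.
Since $H_\mu[T]=T^{|\mu|}$, this is (\ref{cddnp}). \qed

\subsection{\bf Concluding remarks}\label{sec:END}
{\sf Purity.}
We prove purity only in the setting of Theorem \ref{TORUS}. In general,
Theorem \ref{MAIN} is a statement about weight polynomials. It gives the
perverse Poincar\'e polynomial whenever $H^*(\cM_\gamma)$ is pure. Our
passage to zero residues with $m>1$ also uses the torus action.
\smallskip

{\sf Character varieties.}
In \cite{CDDNP}, the polynomial $P_m$ is also expected to describe the
weight filtration of the twisted wild character variety. That step is the
twisted wild $P=W$ conjecture, which we do not prove. Nor do we use or
prove their intermediate statements about refined stable pairs on
threefolds.

\end{document}
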